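\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\yb}{\mathbf{y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\id}{Id}
\renewcommand{\Re}{\operatorname{Re}}

\title{Dynamical zeta functions in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a smooth closed oriented Riemannian manifold of nonpositive curvature and let $\zeta(s)$ be the Ruelle zeta function of its regular closed geodesics. We prove that $\zeta$ continues meromorphically to the half-plane $\Re s>\chi$, where $\chi$ is the largest rate of volume expansion of the geodesic flow on its singular set. For every nonpositively curved surface, with no assumption on the set where the curvature vanishes, $\zeta$ is holomorphic for $\Re s>0$. The half-plane is optimal in each dimension $n\geqslant2$: there are smooth metrics, negatively curved outside one hypersurface, for which $\chi=n-2$ and the line $\Re s=n-2$ is a natural boundary. Thus the continuation to the whole plane, known in negative curvature, fails in rank one.
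\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected oriented $C^\infty$ Riemannian manifold of dimension $n\geqslant 2$ with nonpositive sectional curvature, and let $\varphi_t$ be the geodesic flow on the unit tangent bundle $N=SM$. A vector $v\in N$ is \emph{singular} if its geodesic carries a nonzero parallel normal Jacobi field, and \emph{regular} otherwise. The singular vectors form a compact invariant set $\Sing$. The flow is Anosov exactly when this set is empty \cite{Eb}, and $M$ has rank one when $\Sing\neq N$.

Let $\mathcal P$ be the set of oriented regular closed geodesics, iterates included. For $\gamma\in\mathcal P$ we write $\ell(\gamma)$ for its length and $\ell^\sharp(\gamma)$ for its primitive length. A free homotopy class contains at most one element of $\mathcal P$, so the Ruelle zeta function
\begin{equation}\label{eq:zeta}
\zeta(s)=\prod_{\gamma\in\mathcal P\ \mathrm{primitive}}\bigl(1-\e^{-s\ell(\gamma)}\bigr)
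=\exp\Bigl(-\sum_{\gamma\in\mathcal P}\frac{\ell^\sharp(\gamma)}{\ell(\gamma)}\e^{-s\ell(\gamma)}\Bigr)
\end{equation}
is defined for $\Re s\gg1$.

The question of continuing such products goes back to Smale \cite{Sm}, and for uniformly hyperbolic flows it is settled. The real analytic case is due to Ruelle \cite{Ru76}, Rugh \cite{Rugh96} and Fried \cite{Fr}. Smooth Anosov flows were treated by Giulietti--Liverani--Pollicott \cite{GLP} and by Dyatlov--Zworski \cite{DZ}, and Axiom A flows by Dyatlov--Guillarmou \cite{DG}. In particular, $\zeta$ is meromorphic on $\C$ if the curvature is negative.

Much of the ergodic theory of negative curvature survives in rank one: the uniqueness of the measure of maximal entropy \cite{Kn} and of many other equilibrium states \cite{BCFT}, and the prime geodesic theorem \cite{Ri}. It is natural to ask whether the continuation of $\zeta$ survives too. The known proofs do not apply, since the stable and unstable bundles intersect on $\Sing$ and regular closed geodesics may be arbitrarily close to degenerate. We are not aware of an earlier continuation theorem for rank one geodesic flows that are not Anosov. The closest results we know concern analytic maps with finitely many neutral periodic orbits (Rugh \cite{Rugh99}, Baladi--Pujals--Sambarino \cite{BPS}).

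Let $P_t(v)$ be the restriction of $\dd\varphi_t(v)$ to the contact bundle, and set
\[
\Lambda_t(v)=\max_{0\leqslant j\leqslant 2n-2}\|\wedge^jP_t(v)\|,\qquad
\chi=\lim_{t\to\infty}\frac1t\log\sup_{v\in\Sing}\Lambda_t(v)\geqslant0 .
\]
The limit exists by submultiplicativity. If $\Sing$ is empty we put $\chi=0$. On a surface the curvature vanishes along singular geodesics, so $\Lambda_t$ grows linearly there and $\chi=0$.

\begin{theo}\label{thm:main}
The function $\zeta(s)$ has a meromorphic continuation to $\{\Re s>\chi\}$. If $n=2$, it has a holomorphic continuation to $\{\Re s>0\}$.
\end{theo}

One may also insert in \eqref{eq:zeta} one factor for each primitive free homotopy class of singular closed geodesics. By Lemma \ref{lem:sing} the additional product converges absolutely for $\Re s>\chi$, so Theorem \ref{thm:main} is not affected.

The second result shows that the half-plane cannot be enlarged. Its hypothesis is satisfied by every closed oriented hyperbolic surface, and by suitable arithmetic manifolds in every dimension \cite{Mi}.

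\begin{theo}\label{thm:boundary}
Let $M$ be a closed oriented hyperbolic manifold of dimension $n\geqslant2$ containing a closed connected embedded two-sided totally geodesic hypersurface $\Sigma$. Then $M$ carries a smooth metric of nonpositive curvature, negatively curved on $M\setminus\Sigma$, such that $\chi=n-2$ and $\zeta$ has no meromorphic continuation across any point of the line $\Re s=n-2$.
\end{theo}

Hence $\{\Re s>0\}$ is exactly the largest half-plane to which the zeta functions of all nonpositively curved metrics on a surface of genus at least two can be continued. A single closed geodesic along which the curvature vanishes is enough to create the natural boundary. For $n\geqslant3$, Theorem \ref{thm:main} has content only when $\chi$ is smaller than the topological entropy. By the entropy gap of Knieper \cite{Kn}, this is so for the metrics of Theorem \ref{thm:boundary}. We do not know whether $\chi$ can always be replaced by the entropy of $\Sing$. Our examples are not real analytic.

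We now describe the proofs. As in Faure--Roy--Sj\"ostrand \cite{FRS} and Faure--Sj\"ostrand \cite{FS}, we let the flow act on a Sobolev space defined by an escape function. The usual escape functions need disjoint stable and unstable cones. Ours is built instead from the quadratic form $\la J,J'\ra$ on Jacobi fields, whose monotonicity is a classical tool (compare \cite{Le}). It changes its order in a shrinking neighbourhood of the null cone of this form. The trace formula of Guillemin \cite{Gu} is replaced by an approximate one. After mollification at a scale $\e^{-\beta t}$, with $\beta$ arbitrarily small, the alternating trace on exterior powers still counts the closed geodesics that spend a definite fraction of their time away from $\Sing$, and the other ones are few. To pass from traces to $\zeta$ we use powers of a time-averaged propagator, a device used for Anosov actions in \cite{GGW}.

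For Theorem \ref{thm:boundary} we perturb a warped collar of $\Sigma$ so that the geodesics crossing it keep their lengths, as for lens equivalent surfaces of revolution (see \cite{CH}). Only very long closed geodesics are affected. Two zeta functions that agree to such a high order cannot both be bounded beyond the line $\Re s=\chi$, and Baire's theorem concludes. A comparison of this kind is used for random zeta functions by Nakano--Suzuki \cite{NS}. For H\"older suspension flows, obstructions to continuation were found by Gallavotti \cite{Ga} and Pollicott \cite{Po}.

In \S\ref{sec:geo} we collect the estimates on Jacobi fields. The Sobolev spaces are constructed in \S\ref{sec:op} and the trace formula is proved in \S\ref{sec:trace}. Theorems \ref{thm:main} and \ref{thm:boundary} are proved in \S\ref{sec:mero} and \S\ref{sec:boundary}. Appendix \ref{app} contains polynomial bounds for the derivatives of the distance function.

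\section{Geometrical setting}\label{sec:geo}

\subsection{Jacobi fields}
We equip $N$ with the Sasaki metric, whose volume $\dd v$ is the Liouville measure. Let $X$ be the generator of $\varphi_t$ and let $\mathcal E=X^\perp$ be the contact bundle. Under the usual identification $\mathcal E_v=v^\perp\oplus v^\perp$ we have
\[
P_t(v)\bigl(J(0),J'(0)\bigr)=\bigl(J(t),J'(t)\bigr),
\]
where $J$ is a normal solution of the Jacobi equation $J''+RJ=0$ along the geodesic of $v$. Here $R\leqslant0$. We fix $C_0>0$ such that $\Lambda_t\leqslant\e^{C_0t}$ and $\|P_t^{-1}\|\leqslant\e^{C_0t}$ for $t\geqslant0$, and such that the number of free homotopy classes of loops of length at most $T$ is $O(\e^{C_0T})$.

The functions $|J|$ and $|J|^2$ are convex. Since $R$ is bounded, $\sup|J'|\leqslant C\sup|J|$ on every interval of length one. Therefore
\begin{equation}\label{eq:ends}
|J(\tau)|+|J'(\tau)|\leqslant C\max\bigl(|J(0)|,|J(t)|\bigr),\qquad 0\leqslant\tau\leqslant t,\quad t\geqslant1 .
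\end{equation}
For a normal field $Y$ put $I_{[t',t'']}(Y)=\int_{t'}^{t''}\bigl(|Y'|^2-\la RY,Y\ra\bigr)\dd\tau$. For Jacobi fields,
\begin{equation}\label{eq:mono}
\la J,J'\ra(t)-\la J,J'\ra(0)=I_{[0,t]}(J)\geqslant0 .
\end{equation}

We shall sort orbit segments according to the size of
\[
\mathcal D(v,t)=\int_0^t\dist(\varphi_\tau v,\Sing)\,\dd\tau ,
\]
where the distance to the empty set is taken to be $1$. This quantity does not change when the segment is reversed. A similar decomposition is used in \cite{BCFT}.

\subsection{Segments close to the singular set}

\begin{lemm}\label{lem:sing}
For every $\ep>0$ there are $\eta,C>0$ with the following properties.
\begin{enumerate}
\item If $\mathcal D(v,t)\leqslant\eta t$, then $\Lambda_t(v)\leqslant C\e^{(\chi+\ep)t}$.
\item At most $C\e^{(\chi+\ep)T}$ free homotopy classes contain a closed geodesic whose initial vector $v$ and length $\ell\leqslant T$ satisfy $\mathcal D(v,\ell)\leqslant\eta\ell$.
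\end{enumerate}
\end{lemm}

\begin{proof}
By Ruelle's inequality \cite{Ru78} and the variational principle, the topological entropy of the flow on $\Sing$ is at most $\chi$. Let $10\iota$ be smaller than the injectivity radius of $M$. For large $t_0$, the set $\Sing$ is covered by at most $\e^{(\chi+\ep/2)t_0}$ open Bowen balls of length $t_0$ and radius $\iota$, and $\Lambda_{t_0}<\e^{(\chi+\ep/2)t_0}$ on $\Sing$. Let $\mathcal U$ be an open neighbourhood of $\Sing$ with both properties. Outside $\mathcal U$ we have $\mathcal D(\cdot,t_0)\geqslant c_0>0$.

Cut a segment with $\mathcal D(v,t)\leqslant\eta t$ into blocks of length $t_0$. Call a block bad if it starts outside $\mathcal U$ or is the last one. There are at most $\eta t/c_0+1$ bad blocks, and (1) follows by submultiplicativity if $\eta$ is small.

To each block assign a Bowen ball containing its initial vector, using a fixed finite cover of $N$ for the bad blocks. For small $\eta$, the positions of the bad blocks and their balls can be chosen in at most $C\e^{\ep t/4}$ ways. So there are at most $C\e^{(\chi+3\ep/4)t}$ itineraries. Two closed geodesics with the same itinerary, whose lengths differ by less than $\iota$, are freely homotopic. This proves (2).
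\end{proof}

\subsection{Regular segments}

\begin{lemm}\label{lem:reg}
For every $\eta>0$ there are $c>0$ and $t_1\geqslant2$ such that the following holds when $t\geqslant t_1$ and $\mathcal D(v,t)\geqslant\eta t$.
\begin{enumerate}
\item Every normal field along the segment satisfies $I_{[0,t]}(Y)\geqslant|Y(0)|^2/(4t)$.
\item Every normal Jacobi field with $\la J,J'\ra(0)\geqslant0$ satisfies $|J(t)|\geqslant\e^{ct}(|J(0)|+|J'(0)|)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that $v_j\to v'$ and that unit normal fields $Y_j$ along the geodesics of $v_j$ satisfy $I_{[-j,j]}(Y_j)\to0$. A subsequence converges to a parallel unit field with $RY=0$, so $v'\in\Sing$. Hence there are $\tau_0,c'>0$ such that $I_{[-\tau_0,\tau_0]}(Y)\geqslant c'$ for every unit normal field along the geodesic of a vector at distance at least $\eta/2$ from $\Sing$. Our segment spends a time at least $\eta t/C$ at such vectors. Integrating over these times, we find $c_1>0$ such that for large $t$
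\begin{equation}\label{eq:unit}
I_{[1,t]}(Y)\geqslant c_1t\qquad\text{for every unit normal field $Y$ on $[1,t]$}.
\end{equation}

If $|Y|\geqslant|Y(0)|/2>0$ on $[0,t]$, then $I_{[0,t]}(Y)\geqslant\frac14|Y(0)|^2I_{[0,t]}(Y/|Y|)$ and \eqref{eq:unit} applies. Otherwise $\int_0^t|Y'|^2\geqslant|Y(0)|^2/(4t)$. This gives (1).

In (2), the function $|J|$ is nondecreasing, and we may assume $J\neq0$. By \eqref{eq:ends}, $|J(1)|\geqslant(|J(0)|+|J'(0)|)/C$, and $u=|J|'/|J|$ satisfies $0\leqslant u\leqslant C$ on $[1,t]$. With $Y=J/|J|$, the Jacobi equation gives $u'+u^2=|Y'|^2-\la RY,Y\ra$. Thus
\[
C\log\frac{|J(t)|}{|J(1)|}\geqslant\int_1^tu^2\geqslant c_1t-C . \qedhere
\]
\end{proof}

\subsection{Closed geodesics}\label{subsec:closed}
Write $M=\Gamma\backslash\wt M$. By the flat strip theorem (see \cite{Ba}), a geodesic $\gamma\in\mathcal P$ is the only closed geodesic in its free homotopy class. The centraliser of a corresponding element of $\Gamma$ preserves its unique axis, so it is generated by a translation of length $\ell^\sharp(\gamma)$.

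The Poincar\'e map $P_\gamma$ has no eigenvalue of modulus one. Indeed, an eigenvector would give a complex Jacobi field with $|J|$ convex and periodic, hence constant, and $J$ would be parallel by \eqref{eq:mono}. Nonzero unstable Jacobi fields do not vanish, so the unstable bundle of $\gamma$ is isomorphic to its normal bundle, which is orientable. It follows that
\begin{equation}\label{eq:sign}
(-1)^{n-1}\det(\id-P_\gamma)>0,\qquad\gamma\in\mathcal P .
\end{equation}

\section{Transfer operators}\label{sec:op}

Until the end of \S\ref{sec:mero} we fix $\ep>0$, and $\eta$ is the number given by Lemma \ref{lem:sing}.

\subsection{The escape function}
Describe $\xi\in T^*_vN$ by $\xi_0=\xi(X)$ and by the pair $(p,q)\in\mathcal E_v$ such that $\xi(a,b)=\la p,b\ra-\la q,a\ra$ for $(a,b)\in\mathcal E_v$. Let $\Phi_t$ be the symplectic lift of $\varphi_t$ to $T^*N$. The Wronskian of two Jacobi fields is constant, so $\Phi_t$ preserves $\xi_0$ and acts on $(p,q)$ by $P_t$. Put $\la\xi\ra=(1+|\xi|^2)^{1/2}$ and
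\[
Q=\la p,q\ra,\qquad \vartheta=Q\,\la\xi\ra^{-7/4},\qquad \mu=\mathfrak f(\vartheta),\qquad \mathfrak f(x)=x+\sqrt{1+x^2}.
\]
The function $\mathfrak f$ is positive and increasing, $\mathfrak f(-x)=1/\mathfrak f(x)$, and
\begin{equation}\label{eq:f}
\mathfrak f(\lambda x)\geqslant\min(\lambda,\lambda^{-1})\,\mathfrak f(x),\qquad\lambda>0 .
\end{equation}
By \eqref{eq:mono}, $Q\circ\Phi_t\geqslant Q$ for $t\geqslant0$. Together with \eqref{eq:f}, this shows that $\mu/\mu\circ\Phi_t$ is bounded, locally uniformly in $t\geqslant0$.

\begin{lemm}\label{lem:escape}
There are $\nu,C,t_1>0$ such that the weight $w=\mu^{-\nu}$ satisfies, for every $t\geqslant t_1$,
\[
\limsup_{|\xi|\to\infty,\ |\xi_0|\leqslant\e^{-C_0t}|(p,q)|}\ \Lambda_t(v)\,\frac{w(\Phi_t(v,\xi))}{w(v,\xi)}\leqslant Ct^\nu\e^{(\chi+\ep)t},
\]
the upper limit being uniform in $v$.
\end{lemm}

\begin{proof}
Let $t\geqslant1$ and let $J$ be the Jacobi field with initial data $(p,q)$. Write $Q_\tau,\vartheta_\tau,\mu_\tau$ for the values at $\Phi_\tau\xi$, and put $Z_\tau=\la\Phi_\tau\xi\ra$. We claim that, with $c>0$ independent of $t$ and $\xi$,
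\begin{equation}\label{eq:cases}
\frac{\mu_t}{\mu_0}\geqslant\frac ct\times
\begin{cases}
\max(1,Z_t/Z_0)^{1/4}&\text{if } Q_0\geqslant0,\\
\max(1,Z_0/Z_t)^{1/4}&\text{if } Q_t\leqslant0,\\
1&\text{if } Q_0<0<Q_t .
\end{cases}
\end{equation}
The third case is clear, and the second follows from the first by reversing time. Let $Q_0\geqslant0$, and let $C_1$ be a large constant. If $Z_t\leqslant C_1Z_0$, then $\vartheta_t\geqslant C_1^{-2}\vartheta_0$ and \eqref{eq:f} applies. Suppose that $Z_t>C_1Z_0$. Since $|J|$ is nondecreasing, \eqref{eq:ends} gives $Z_t^2\leqslant Z_0^2+C|J(t)|^2$. Hence $|J(t)|^2\geqslant Z_t^2/(2C)\geqslant2|J(0)|^2$. By the convexity of $|J|^2$,
\[
2Q_t\geqslant\frac{|J(t)|^2-|J(0)|^2}{t}\geqslant\frac{Z_t^2}{4Ct}.
\]
Thus $\mu_t\geqslant\vartheta_t\geqslant Z_t^{1/4}/(8Ct)$, while $\mu_0\leqslant3Z_0^{1/4}$. This proves \eqref{eq:cases}.

If $\mathcal D(v,t)\leqslant\eta t$, the required bound follows, for any $\nu$, from \eqref{eq:cases} and Lemma \ref{lem:sing}.

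Assume now that $\mathcal D(v,t)\geqslant\eta t$ and $t\geqslant t_1$, with $t_1$ from Lemma \ref{lem:reg}. For large $\xi$ in the cone of the statement, $Z_0$ and $Z_t$ are at most twice the norms of $(J,J')(0)$ and $(J,J')(t)$, respectively. In the first two cases of \eqref{eq:cases}, we apply Lemma \ref{lem:reg}(2) to the segment or to its reverse, and obtain $\mu_t/\mu_0\geqslant\e^{c_2t}/(Ct)$ with some $c_2>0$. This suffices if $\nu\geqslant C_0/c_2$. In the third case put $Z=\max(Z_0,Z_t)$. Lemma \ref{lem:reg}(1), applied from both ends, and \eqref{eq:ends} give $Q_t+|Q_0|=I_{[0,t]}(J)\geqslant Z^2/(Ct)$. Therefore
\[
\frac{\mu_t}{\mu_0}=\mathfrak f(\vartheta_t)\,\mathfrak f(|\vartheta_0|)\geqslant\vartheta_t+|\vartheta_0|\geqslant\frac{Z^{1/4}}{Ct},
\]
which tends to infinity with $|\xi|$.
\end{proof}

\subsection{The Sobolev space}
Let $\mathcal F=\bigoplus_j\wedge^j\mathcal E\otimes\C$. The transfer operators $U_t$ act on its sections by
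\[
(U_tu)(\varphi_tv)=\wedge P_t(v)\,u(v),\qquad\text{and we put}\quad U_f=\int f(t)U_t\,\dd t,\quad f\in C_c^\infty(0,\infty).
\]
All operators below preserve the degree $j$.

The function $\vartheta$ is a symbol of order $1/4$ and type $(1,0)$, and all derivatives of $\log\mathfrak f=\operatorname{arcsinh}$ are bounded. So in local coordinates
\begin{equation}\label{eq:symbol}
|\partial_v^\alpha\partial_\xi^\beta w|\leqslant C_{\alpha\beta}\,w\,\la\xi\ra^{|\alpha|/4-3|\beta|/4},\qquad
C^{-1}\la\xi\ra^{-\nu}\leqslant w\leqslant C\la\xi\ra^{\nu}.
\end{equation}
Thus $w$ is a hypoelliptic symbol of type $(3/4,1/4)$, and we may use the calculus of such symbols \cite{Ho67}, \cite[\S\S3--6]{Sh}. For a positive function $w_1$ with the properties \eqref{eq:symbol}, let $S(w_1)$ consist of the symbols whose derivatives are $O(w_1\la\xi\ra^{|\alpha|/4-3|\beta|/4})$. The usual expansions for products, adjoints and changes of variables respect these classes, and their subprincipal terms gain a factor $\la\xi\ra^{-1/2}$. An operator with principal symbol $w_1$ has a parametrix with principal symbol $1/w_1$. An operator $B$ with principal symbol $b\in S(1)$ is bounded on $L^2$, and
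\begin{equation}\label{eq:ess}
\limsup_i\|Bu_i\|_{L^2}\leqslant\limsup_{|\xi|\to\infty}\|b(v,\xi)\|
\end{equation}
for every sequence of unit vectors $u_i$ tending weakly to zero.

Let $W_1$ have principal symbol $w^{1/2}\id_{\mathcal F}$. Let $W$ be the sum of $W_1^*W_1$ and the orthogonal projector onto its kernel, which is a finite dimensional space of smooth sections. Then $W$ is invertible on smooth sections and on distributions, and $W^{-1}$ has principal symbol $1/w$. Define
\[
\mathcal H=W^{-1}L^2(N,\mathcal F),\qquad\|u\|_{\mathcal H}=\|Wu\|_{L^2}.
\]
We have $H^\nu\subset\mathcal H\subset H^{-\nu}$, and smooth sections are dense in $\mathcal H$.

Write $U_t=\mathcal T_tM_t$, where $\mathcal T_t$ is the unitary operator of transport along the flow by a metric connection and $M_t$ is a bundle map of norm $\Lambda_t(v)$. If $G$ is a classical operator of order zero with scalar principal symbol $\sigma_G$, then
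\begin{equation}\label{eq:egorov}
WU_tGW^{-1}=\mathcal T_tB_t,\qquad\text{where $B_t$ has principal symbol }\ \frac{w\circ\Phi_t}{w}\,\sigma_G\,M_t\in S(1).
\end{equation}
In particular $(U_t)_{t\geqslant0}$ is a locally bounded, hence strongly continuous, semigroup on $\mathcal H$.

\subsection{The essential spectral radius}
Fix $\psi_1\in C_c^\infty(1,2)$ with $\psi_1\geqslant0$ and $\int\psi_1=1$. Put $\psi(t)=\delta^{-1}\psi_1(t/\delta)$, where $\delta>0$ will be chosen in \S\ref{subsec:renewal}. Set
\[
f_{m,s}(t)=\psi^{*m}(t)\,\e^{-st},\qquad A_s=U_{f_{1,s}},\qquad\text{so that}\quad A_s^m=U_{f_{m,s}} .
\]
Here $\psi^{*m}$ is the convolution power, supported in $[m\delta,2m\delta]$. The family $s\mapsto A_s$ of bounded operators on $\mathcal H$ is entire, and $\|A_s\|\to0$ as $\Re s\to+\infty$.

\begin{prop}\label{prop:ess}
For $\Re s>\chi+\ep$, the essential spectral radius of $A_s$ on $\mathcal H$ is at most $\e^{-\delta(\Re s-\chi-\ep)}<1$.
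\end{prop}

\begin{proof}
Let $m\delta\geqslant t_1$. Choose $G$ microlocally equal to the identity near $\{\xi_0=0\}$, with $0\leqslant\sigma_G\leqslant1$ and $\sigma_G$ supported in $\{|\xi_0|\leqslant\e^{-2m\delta C_0}|(p,q)|\}$. The generator $L$ of $U_t$ is elliptic where $\xi_0\neq0$. Hence, for every $j$, we have $\id-G=L^jG_j$ modulo a smoothing operator, with $G_j$ of order $-j$. Since $U_fL^j=(-1)^jU_{f^{(j)}}$ is bounded on all Sobolev spaces, $A_s^m(\id-G)$ is smoothing. So it is compact on $\mathcal H$.

Let $u_i$ be unit vectors of $\mathcal H$ tending weakly to zero. By \eqref{eq:ess}, \eqref{eq:egorov}, Lemma \ref{lem:escape} and Fatou's lemma for bounded functions,
\[
\limsup_i\|A_s^mu_i\|_{\mathcal H}\leqslant C\int\psi^{*m}(t)\,t^\nu\e^{-(\Re s-\chi-\ep)t}\dd t\leqslant C(2m\delta)^\nu\e^{-m\delta(\Re s-\chi-\ep)} .
\]
This bounds the essential norm of $A_s^m$. It remains to take $m$-th roots.
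\end{proof}

\section{An approximate trace formula}\label{sec:trace}

\subsection{Mollified traces}
Let $k\geqslant1$. Choose a radial function $\varrho\in C_c^\infty(\R^{2n-1})$ supported in the unit ball, with integral $1$ and with vanishing moments of orders $1,\dots,k-1$. Put $\varrho_h(\yb)=h^{1-2n}\varrho(\yb/h)$ and, for small $h>0$,
\[
E_hu(v)=\int_{T_vN}\varrho_h(\yb)\,(\wedge\mathsf T)\,u(\exp_v\yb)\,\dd\yb .
\]
Here $\mathsf T$ is the transport of $\mathcal E$ to $v$ along the short geodesic, for a metric connection. The $E_h$ form a bounded family of operators of order zero and type $(1,0)$, and $E_hu\to u$ in $C^\infty$ for smooth $u$. Hence $E_h\to\id$ strongly on $\mathcal H$. The inclusion $H^{\nu+2n}\to H^\nu$ is of trace class, so the trace norm on $\mathcal H$ satisfies
\begin{equation}\label{eq:trnorm}
\|E_h\|_{\mathrm{tr}}\leqslant C_kh^{-\nu'},\qquad\nu'=2\nu+2n .
\end{equation}
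The exponent $\nu'$ does not depend on $k$. We write $\str$ for the sum of the traces in degree $j$, taken with the signs $(-1)^{j+n-1}$.

\begin{prop}\label{prop:trace}
There is $C>0$, depending on $\ep$ and $\varrho$, such that for $T\geqslant C$, $0<h\leqslant T^{-C}$ and every smooth $f$ supported in $[T/2,T]$,
\[
\Bigl|\sum_{\gamma\in\mathcal P}\ell^\sharp(\gamma)f(\ell(\gamma))-\str(E_hU_f)\Bigr|
\leqslant T^C\Bigl(h^{1-2n}\sup_t|f(t)|\e^{(\chi+\ep)t}+h^k\e^{C_0T}\|f\|_{C^k}\Bigr).
\]
If $n=2$, the same estimate holds with $\str$ replaced by the trace in degree one.
\end{prop}

\subsection{Proof of Proposition \ref{prop:trace}}
Integrating the smooth kernel of $E_hU_f$ over the diagonal, we get
\begin{equation}\label{eq:kernel}
\str(E_hU_f)=(-1)^{n-1}\int_N\int f(t)\,\varrho_h(\yb)\,\mathsf j\,\det\bigl(\id-\mathsf TP_t(v)\bigr)\,\dd t\,\dd v ,
\end{equation}
where $\yb=\exp_v^{-1}(\varphi_tv)$. The Jacobian $\mathsf j$ is a fixed smooth function of $(v,\varphi_tv)$, equal to $1$ on the diagonal.

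\smallskip
\emph{Step 1: endpoint coordinates.} Parametrise $(v,t)$ by the endpoints $(x,z)\in\wt M\times\wt M$ of a lift of the segment, modulo $\Gamma$. When $\varphi_tv$ is close to $v$, we have $z=\gamma x'$ for a unique $\gamma\in\Gamma$ with $x'$ close to $x$. So \eqref{eq:kernel} splits into a sum over conjugacy classes. The term of $[\gamma]$ is an integral over pairs $(x,x')$ of nearby points, modulo the centraliser of $\gamma$.

Let $S_0$ and $S_1$ send the boundary values $(J(0),J(t))$ of a normal Jacobi field to $(J,J')(0)$ and $(J,J')(t)$, respectively. Then $P_t=S_1S_0^{-1}$, and the entries of $S_0,S_1$ are constants or second derivatives of $\dist(x,z)$. In oriented orthonormal frames, $1/\det S_0$ is the determinant of the map $J'(0)\mapsto J(t)$ on fields with $J(0)=0$. This is the density of the volume in polar coordinates about $x$. Consequently
\[
\det(\id-\mathsf TP_t)\,\dd t\,\dd v=\det(S_0-\mathsf TS_1)\,\dd x\,\dd x' .
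\]
The vectors $v$ and $\varphi_tv$ are first derivatives of $\dist(x,z)$. By Lemma \ref{lem:dist}, the derivatives of any fixed order of $t$, $\yb$, $\mathsf j$ and $\det(S_0-\mathsf TS_1)$ with respect to $(x,x')$ are bounded by powers of $T$. Here $\yb$ is expressed in a local orthonormal frame of $TN$. The choice of frame is immaterial, since $\varrho$ is radial.

\smallskip
\emph{Step 2: nondegeneracy.} Suppose that $|\yb|\leqslant h$ and $\mathcal D(v,t)\geqslant\eta t/2$, with $T/2-1\leqslant t\leqslant T+1$. Consider variations $(\delta x,\delta x')$ with $\delta x\perp v$. Identify the tangent spaces of $M$ at the two ends of the segment by an isometry which is $O(h)$-close to parallel transport and carries $\varphi_tv$ to $v$. Up to an error $O(h)(|\delta x|+|\delta x'|)$, the variation of $\yb$ is
\[
\bigl(\delta x'-\delta x,\ J'(t)-J'(0)\bigr),\qquad J(0)=\delta x,\quad J(t)=(\delta x')^\perp .
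\]
This linear map is uniformly bounded, by \eqref{eq:ends}. If $\delta x'=\delta x$, then \eqref{eq:mono} and Lemma \ref{lem:reg}(1) give
\[
\la J'(t)-J'(0),\delta x\ra=I_{[0,t]}(J)\geqslant|\delta x|^2/(4t).
\]
Hence the differential of $\yb$ on this space of dimension $2n-1$ is invertible, and its inverse has norm $O(T)$.

\smallskip
\emph{Step 3: the regular tubes.} Let $\mathcal G$ be the set of closed geodesics of length $\ell\in[T/2-1,T+1]$ with $\mathcal D(v,\ell)\geqslant\eta\ell/2$. This condition does not depend on the initial vector, and $\mathcal G\subset\mathcal P$. For an element of $\mathcal G$ with axis $c$, write
\[
x=\exp_{c(\sigma)}u_1,\quad x'=\exp_{c(\sigma)}u_2,\qquad u_1\perp\dot c(\sigma),\quad 0\leqslant\sigma<\ell^\sharp .
\]
We apply the inverse function theorem with the bounds of Steps 1 and 2. It gives $C_1$ such that, for each $\sigma$, the map $u=(u_1,u_2)\mapsto\yb$ is a diffeomorphism of $\{|u|<T^{-C_1}\}$ onto a set containing the ball of radius $T^{-C_1-2}$ about $0$. The derivatives of its inverse are bounded by powers of $T$. Call $\{|u|<T^{-C_1}\}$ the tube of the geodesic. By \S\ref{subsec:closed}, different tubes belong to different conjugacy classes, so they are disjoint.

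For $h\leqslant T^{-C_1-2}$, a tube contributes to \eqref{eq:kernel} a term
\[
\int_0^{\ell^\sharp}\!\!\int\varrho_h(\yb)\,\Psi(\sigma,\yb)\,\dd\yb\,\dd\sigma
=\int_0^{\ell^\sharp}\Psi(\sigma,0)\,\dd\sigma+O\bigl(T^Ch^k\|f\|_{C^k}\bigr).
\]
Indeed, $\Psi$ does not depend on $h$ and its $C^k$ norm in $\yb$ is at most $T^C\|f\|_{C^k}$, so Taylor's formula and the moment conditions apply. The main term is the limit of this contribution as $h\to0$, and we compute it in the variables $(v,t)$. Transversally to the closed orbit, the differential of $\yb$ is $(P_\gamma-\id)\oplus\id$ on $\mathcal E_v\oplus\R$. So the limit is
\[
\ell^\sharp f(\ell)\,\frac{(-1)^{n-1}\det(\id-P_\gamma)}{|\det(\id-P_\gamma)|}=\ell^\sharp f(\ell),
\]
by \eqref{eq:sign}. There are $O(\e^{C_0T})$ tubes, which accounts for the second error term.

\smallskip
\emph{Step 4: the remaining terms.} Let $(v,t)$ lie in the support of the integrand of \eqref{eq:kernel}, with $\mathcal D(v,t)\geqslant\eta t$. By Steps 1 and 2 and the inverse function theorem, $\yb$ has a zero within distance $CTh$ of $(x,x')$, provided $h$ is smaller than a suitable negative power of $T$. This zero is a closed geodesic in the same class. By the last assertion of Lemma \ref{lem:dist}, its length and its value of $\mathcal D$ differ from those of $(v,t)$ by at most $1$. Hence it belongs to $\mathcal G$, and $(v,t)$ lies in its tube.

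Outside the tubes, the integrand is therefore supported where $\mathcal D(v,t)\leqslant\eta t$. There $|\det(\id-\mathsf TP_t)|\leqslant C\Lambda_t\leqslant C\e^{(\chi+\ep)t}$ by Lemma \ref{lem:sing}(1), and $|\varrho_h|\leqslant Ch^{1-2n}$. This part of \eqref{eq:kernel} is bounded by the first error term. By Lemma \ref{lem:sing}(2), applied to each unit interval of lengths, so is the sum of $\ell^\sharp|f(\ell)|$ over $\mathcal P\setminus\mathcal G$.

Finally, if $n=2$, the maps $\wedge^0P_t$ and $\wedge^2P_t$ are isometries. The traces in degrees $0$ and $2$ are then $O(h^{-3}\|f\|_{L^1})$, and they can be moved into the first error term. \qed

\section{Meromorphic continuation}\label{sec:mero}

Set
\[
\Theta_m(s)=\sum_{\gamma\in\mathcal P}\ell^\sharp(\gamma)f_{m,s}(\ell(\gamma)),\qquad
D(z,s)=\exp\Bigl(-\sum_{m\geqslant1}\frac{z^m}{m}\Theta_m(s)\Bigr).
\]
Each $\Theta_m$ is entire. The series converges for small $|z|$, locally uniformly in $s$, and it converges for $|z|\leqslant 2$ if $\Re s\gg1$.

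\subsection{Relation with the zeta function}\label{subsec:renewal}
Let $\hat\psi_1$ be the Laplace transform of $\psi_1$. The Laplace transform of $t\sum_m\psi_1^{*m}(t)/m$ is $-\hat\psi_1'/(1-\hat\psi_1)$. We have $|\hat\psi_1(\lambda)|<1$ for $\Re\lambda\geqslant0$, $\lambda\neq0$, and $\hat\psi_1$, $\hat\psi_1'$ decay rapidly in vertical strips. So there is $c_*>0$ such that the only pole in $\{\Re\lambda\geqslant-c_*\}$ is a simple one at $0$, with residue $1$. Shifting the contour in the inversion formula and rescaling, we find
\[
\sum_{m\geqslant1}\frac{\psi^{*m}(t)}{m}=\frac1t\bigl(1+O(\e^{-c_*t/\delta})\bigr).
\]
We now fix $\delta<c_*/C_0$. Comparison with \eqref{eq:zeta} gives
\begin{equation}\label{eq:Dzeta}
\zeta(s)=D(1,s)\,\e^{H(s)},\qquad\Re s\gg1,
\end{equation}
where $H$ is holomorphic for $\Re s>0$.

\subsection{Asymptotics of the traces}
Let $\Re s_0>\chi+\ep$. Choose $r<1$ and a closed disc $V$ centred at $s_0$ on which $\e^{-\delta(\Re s-\chi-\ep)}\leqslant r$. By Proposition \ref{prop:ess}, after shrinking $V$ we can find $r<r_1<r_2<1$ such that, for $s\in V$, the spectrum of $A_s$ does not meet $\{r_1\leqslant|z|\leqslant r_2\}$. Let $\Pi_s$ be the spectral projector for $\{|z|>r_2\}$. It is holomorphic in $s$ and has a constant finite rank $d$. Moreover $\|A_s^m(\id-\Pi_s)\|\leqslant Cr_1^m$.

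\begin{lemm}\label{lem:asym}
Uniformly for $s\in V$, we have $\Theta_m(s)=\str(A_s^m\Pi_s)+O(r_2^m)$.
\end{lemm}

\begin{proof}
Choose first $\beta>0$ with $\e^{\beta\nu'}r_1<r_2$, and then $k$ with $\e^{2\delta C_0-\beta k}\leqslant r$. We apply Proposition \ref{prop:trace} to $f_{m,s}$ with $T=2m\delta$. The norms $\|f_{m,s}\|_{C^k}$ are bounded, since $\|\psi^{*m}\|_{C^k}\leqslant\|\psi\|_{C^k}$. Using \eqref{eq:trnorm} for the part $\id-\Pi_s$, we obtain for large $m$
\begin{equation}\label{eq:star}
\bigl|\Theta_m(s)-\str(E_hA_s^m\Pi_s)\bigr|\leqslant Ch^{-\nu'}r_1^m,\qquad 0<h\leqslant\e^{-\beta m}.
\end{equation}
Put $h_j=\e^{-\beta(j+d)}$. For $h=h_m$, the right hand side is $O(r_2^m)$. It remains to remove the mollifier, and we may assume $d\geqslant1$.

Fix $j\geqslant m$ and set $x_i=\str\bigl((E_{h_{j+1}}-E_{h_j})A_s^i\Pi_s\bigr)$. By \eqref{eq:star},
\[
|x_i|\leqslant C(\e^{\beta\nu'}r_1)^j,\qquad j\leqslant i<j+d .
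\]
The sequence $(x_i)$ satisfies the linear recurrence given by the characteristic polynomial of $A_s$ on the range of $\Pi_s$. Its companion matrix $K_s$ is continuous in $s$ and has its spectrum in $\{|z|>r_2\}$, so $\|K_s^{-i}\|\leqslant Cr_2^{-i}$ on $V$. Solving the recurrence backwards, we get
\[
|x_m|\leqslant Cr_2^m\,(\e^{\beta\nu'}r_1/r_2)^j .
\]
Now sum over $j\geqslant m$. Since $E_h\to\id$ strongly and $\Pi_s$ has finite rank, the result is $\str\bigl((\id-E_{h_m})A_s^m\Pi_s\bigr)=O(r_2^m)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Denote by $(A_s\Pi_s)_j$ the part of degree $j$. By Lemma \ref{lem:asym},
\begin{equation}\label{eq:det}
D(z,s)=\e^{H_V(z,s)}\prod_{j}\det\bigl(\id-z(A_s\Pi_s)_j\bigr)^{(-1)^{j+n-1}},
\end{equation}
where $H_V$ is holomorphic for $|z|<1/r_2$ and $s$ in the interior of $V$. The operators $\id-A_s$ are Fredholm for $\Re s>\chi+\ep$ and invertible for $\Re s\gg1$. By the analytic Fredholm theorem they are invertible outside a discrete set. So none of the determinants in \eqref{eq:det} vanishes identically at $z=1$, and \eqref{eq:det} defines a meromorphic function $D(1,s)$ near $s_0$.

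Outside the discrete set, $D(1,s)$ is the value at $z=1$ of the meromorphic continuation in $z$ of the germ $D(\cdot,s)$. Hence the local definitions agree with each other, and with the series for $\Re s\gg1$. By \eqref{eq:Dzeta}, $\zeta$ is meromorphic for $\Re s>\chi+\ep$, and $\ep>0$ was arbitrary.

If $n=2$, the last assertion of Proposition \ref{prop:trace} allows us to run the argument in degree one only. Then \eqref{eq:det} contains a single determinant, with exponent $+1$, and $\zeta$ is holomorphic. \qed

\section{Metrics with a natural boundary}\label{sec:boundary}

In this section $M$ and $\Sigma$ are as in Theorem \ref{thm:boundary}.

\subsection{A family of warped collars}
In a collar $\{|r|\leqslant R_0\}$ of $\Sigma$, the hyperbolic metric is $\dd r^2+\cosh^2r\,g_\Sigma$. For small $r_*>0$ there is a smooth function $F$ such that $1+F=\cosh r$ near $r=\pm R_0$, $F''>0$ for $r\neq0$, $F(0)=0$, and
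\[
F(r)=\e^{-1/r}\quad(0<r\leqslant r_*),\qquad F(r)=\e^{-2/|r|}\quad(-2r_*\leqslant r<0).
\]
To construct it, modify $\cosh''$ near $0$, and on each side restore its moments of orders $0$ and $1$ by a small change in $\{R_0/3<|r|<2R_0/3\}$. We call $r>0$ the right side and $r<0$ the left side. Put $y_*=F(r_*)$ and $\mathcal C=\{-2r_*\leqslant r\leqslant r_*\}$.

Let $\mathcal B$ be the set of real $b\in C^\infty(\R)$ supported in $[0,y_*/2]$ with $\|b\|_{C^1}<\ep_0$, where $\ep_0$ is small. It is a convex open subset of a Fr\'echet space, hence a Baire space. For $b\in\mathcal B$, replace the metric in the collar by
\[
g_b=a^2\dd r^2+(1+F)^2g_\Sigma,\qquad a=1+b(F)F' .
\]
We have $(F'/a)'=(F''-b'(F)F'^3)/a^2$, and $|F'|^3\leqslant CF''$ on $\mathcal C$. So for small $\ep_0$ the curvature of the planes containing $\partial_r$ is negative for $r\neq0$ and zero on $\Sigma$. The planes tangent to the level sets of $r$ have negative curvature, and all other sectional curvatures are convex combinations of these two.

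Thus $g_b$ is nonpositively curved, $\Sigma$ is totally geodesic, and $\Sing=S\Sigma$. Along a singular geodesic, $-R$ has the eigenvalue $1$ with multiplicity $n-2$ and the simple eigenvalue $0$, with parallel eigenspaces. Hence $\chi=n-2$. The regular classes are the nontrivial classes with no representative in $\Sigma$, and they do not depend on $b$. The metrics $g_b$ are uniformly equivalent to the hyperbolic metric, so we may use the same $C_0>\chi$ for all of them. Their zeta functions $\zeta_b(s)$ depend continuously on $b$ for $\Re s>C_0$.

\subsection{Excursions}
Along a geodesic $(r(t),x(t))$ in $\mathcal C$, the Clairaut integral $\kappa=(1+F)^2|\dot x|_\Sigma$ is constant, and $a^2\dot r^2=1-\kappa^2/(1+F)^2$. If $\kappa=1$, the geodesic lies in $\Sigma$ or is asymptotic to it. So a regular closed geodesic meets $\mathcal C$ in excursions of two kinds. Those with $\kappa<1$ cross the collar. Those with $\kappa=1+y>1$ stay on one side and turn at the level $F=y$.

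In the variable $z=F$, we have $a|\dd r|=(z^{-1}\log^{-2}z+b(z))|\dd z|$ on the right and $a|\dd r|=(2z^{-1}\log^{-2}z-b(z))|\dd z|$ on the left. An excursion turning on the right at the level $y$ thus lasts
\[
\tau_+(y)=2\int_y^{y_*}\Bigl(\frac1{z\log^2z}+b(z)\Bigr)\frac{(1+z)\,\dd z}{\sqrt{(z-y)(2+z+y)}},
\]
and there is a similar formula for the duration $\tau_-(y)$ on the left. The term with $b$ is bounded. In the other one we put $z=yu$ and use dominated convergence, with $|\log y|/|\log yu|\leqslant1+\log u$. Uniformly in $b$, we obtain as $y\to0$
\begin{equation}\label{eq:tau}
\tau_+(y)\sim L(y),\qquad\tau_-(y)\sim2L(y),\qquad L(y):=\frac{\sqrt2\,\pi}{\sqrt y\,\log^2y}.
\end{equation}

Regular closed geodesics are nondegenerate, so their lengths depend smoothly on the metric. The derivative of the length in a direction $\dot b$ is $\int a\,\dot b(F)F'\dot r^2\dd t$. A monotone passage on one side contributes $\pm\int\dot b(z)\sqrt{1-\kappa^2/(1+z)^2}\,\dd z$, with the sign of $F'$. Therefore \emph{a crossing excursion contributes zero}. An excursion turning at the level $y$ contributes
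\begin{equation}\label{eq:var}
\pm2\int_y^{y_*}\dot b(z)\sqrt{1-\frac{(1+y)^2}{(1+z)^2}}\,\dd z ,
\end{equation}
with the sign $+$ on the right and $-$ on the left.

\begin{lemm}\label{lem:long}
There is $C>0$ such that, for all large $\ell$, at least $\e^{\chi\ell}/(C\ell)$ regular classes have the following property. For every $b\in\mathcal B$, the closed $g_b$-geodesic in the class has length at most $\ell+C$ and makes an excursion on the right lasting at least $\ell-C$.
\end{lemm}

\begin{proof}
Fix a lift $\wt\Sigma$, its stabiliser $\Gamma_\Sigma$ and a point $o\in\wt\Sigma$. Let $\Omega_+$ be the open ball of the sphere at infinity lying on the right of $\wt\Sigma$. It is invariant under $\Gamma_\Sigma$. Taking a high power of an element with both fixed points in $\Omega_+$, we find $\gamma_0\in\Gamma$ and disjoint closed balls $D_\pm\subset\Omega_+$ such that $\gamma_0$ maps the complement of $D_-$ into the interior of $D_+$.

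As $c\to\infty$ in $\Gamma_\Sigma$, the sets $c^{-1}D_-$ accumulate only on $\partial\Omega_+$. For all but finitely many $c$, the element $\gamma=\gamma_0c$ therefore has its attracting fixed point in $D_+$ and its repelling fixed point in $c^{-1}D_-$. These points lie in $\Omega_+$ and are uniformly separated. So the $g_b$-axis of $\gamma$ stays on the right of $\wt\Sigma$. By the Morse lemma it contains a point $x$ whose distance to $o$ is bounded, uniformly in $c$ and $b$. Then $\gamma^{-1}x$ is at a bounded distance from $c^{-1}o\in\wt\Sigma$, and the translation length of $\gamma$ is $\dist(o,co)+O(1)$.

The distance $\rho(t)$ from the axis to $\wt\Sigma$ is convex, hence uniformly bounded on the segment $[\gamma^{-1}x,x]$. The boundary of $\mathcal C$ is strictly convex. By the Riccati equation, so are its outer parallel hypersurfaces, uniformly at bounded distance. Hence $\rho''\geqslant c_0(1-\rho'^2)$, with a uniform $c_0>0$, on the part of the segment outside the lifted collar. This part consists of at most two intervals, and the inequality bounds their lengths. So the excursion lasts $\dist(o,co)-O(1)$.

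For a suitable $C$, at least $\e^{(n-2)\ell}/C$ elements $c\in\Gamma_\Sigma$ satisfy $\ell-C\leqslant\dist(o,co)\leqslant\ell$. A conjugacy class of length $O(\ell)$ has only $O(\ell)$ elements whose axes pass at a bounded distance from $o$. The lemma follows.
\end{proof}

\subsection{Perturbations seen only by long geodesics}
Fix a nonzero $b_*\in C_c^\infty(0,1)$ with $b_*\geqslant0$, and put
\[
b_y(z)=\e^{-\log^2y}\,b_*\bigl((z-y)/y^2\bigr).
\]
Then $b_y\to0$ in $C^\infty$ as $y\to0$. Let $s_1=3C_0+1$.

\begin{lemm}\label{lem:diff}
Let $b\in\mathcal B$ and $u_y(s)=L(y)^{-1}\log|\zeta_{b+b_y}(s)-\zeta_b(s)|$. Then
\[
\limsup_{y\to0}u_y(s)\leqslant C_0-\Re s\quad(\Re s>C_0),\qquad\liminf_{y\to0}u_y(s_1)\geqslant\chi-s_1 .
\]
\end{lemm}

\begin{proof}
Write $L=L(y)$, fix $0<\ep<1/10$, and let $y$ be small. Along the path $b+\lambda b_y$, $0\leqslant\lambda\leqslant1$, all lengths change by a factor $1+o(1)$. By \eqref{eq:var}, only the excursions turning at a level at most $y+y^2$ contribute to their variation. By \eqref{eq:tau}, these last at least $(1-o(1))L$ on the right and $(2-o(1))L$ on the left. Hence the $g_b$-lengths up to $(1-\ep)L$ do not change, and those up to $3L/2$ do not decrease. The first fact gives the upper bound.

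Apply Lemma \ref{lem:long} with $\ell=(1+\ep)L$. By \eqref{eq:tau}, the long excursion of each class it provides turns at a level below $y$, for every $\lambda$. By \eqref{eq:var}, the length of the class increases by at least $y^3\e^{-\log^2y}/C=\e^{-o(L)}$. The ratios $\ell^\sharp/\ell$ in \eqref{eq:zeta} do not depend on the metric. So
\[
\log\zeta_{b+b_y}(s_1)-\log\zeta_b(s_1)\geqslant\e^{(\chi-s_1)(1+\ep)L-o(L)}-\e^{\frac32(C_0-s_1)L+o(L)} .
\]
Since $\frac32(C_0-s_1)=-s_1-\frac12$, the first term dominates if $\ep$ is small. Letting $\ep\to0$ gives the lower bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:boundary}}
Let $\Delta$ be an open disc centred on the line $\Re s=\chi$ and contained in $\{\Re s<C_0\}$, and put $\Omega=\{\Re s>\chi\}\cup\Delta$. We show that the set $\mathcal S$ of those $b\in\mathcal B$ for which $\zeta_b$ extends meromorphically to $\Omega$ is meagre. This suffices, since it is enough to consider countably many discs.

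Exhaust $\Omega$ by increasing domains $\Omega_j\Subset\Omega$, each the union of a rectangle containing $s_1$ and a disc concentric with $\Delta$. For an integer $K$, let $\mathcal B_{j,K}$ be the set of $b$ with the following property: for some monic polynomial $p$ of degree at most $K$, with roots in $\overline{\Omega_j}\cap\{\Re s\leqslant C_0\}$, the function $p\,\zeta_b$ extends holomorphically to $\Omega_j$ and is bounded there by $K$. By Montel's theorem, $\mathcal B_{j,K}$ is closed in $\mathcal B$. So the union of the boundaries of all these sets is meagre. Suppose that some $b\in\mathcal S$ lies outside this union. Then for every $j$ it is an interior point of some $\mathcal B_{j,K}$.

Consider the functions $u_y$ of Lemma \ref{lem:diff} for this $b$. For fixed $j$ and small $y$ there are monic polynomials $p_y$, of bounded degree and with roots in a fixed compact subset of $\{\Re s\leqslant C_0\}$, such that
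\[
u_y+L(y)^{-1}\log|p_y|
\]
is subharmonic on $\Omega_j$ and bounded above by $o(1)$. The added term tends to zero in $L^1(\Omega_j)$ and at every point with $\Re s>C_0$. By Lemma \ref{lem:diff}, these subharmonic functions are bounded below at $s_1$. The compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho83} and a diagonal argument give a sequence $y\to0$ along which $u_y$ converges in $L^1_{\mathrm{loc}}(\Omega)$ to a subharmonic function $u$ with
\[
u\leqslant0\ \text{ on }\Omega,\qquad u(s)\leqslant C_0-\Re s\ \text{ for }\Re s>C_0,\qquad u(s_1)\geqslant\chi-s_1 .
\]

On the half-plane $\Re s>\chi$, the subharmonic function $u(s)+\Re s-\chi$ is bounded above, and its upper limits on the boundary line are nonpositive. By the Phragm\'en--Lindel\"of principle it is nonpositive. It is nonnegative at $s_1$, so it vanishes identically. Thus $u(s)=\chi-\Re s$ on the half-plane. By upper semicontinuity, $u\geqslant0$ at the centre of $\Delta$. Hence $u$ attains its maximum at an interior point of $\Omega$ and is constant, which is a contradiction. \qed

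\appendix

\section{Derivatives of the distance function}\label{app}

\begin{lemm}\label{lem:dist}
For every $k$ there is $C_k$ such that, if $T\geqslant2$ and $1\leqslant\dist(x,z)\leqslant T$, the covariant derivatives of order at most $k$ of $\dist$ at $(x,z)\in\wt M\times\wt M$ are bounded by $T^{C_k}$. Moreover, for $0\leqslant\tau\leqslant1$, consider the unit tangent vector of $[x,z]$ at distance $\tau\dist(x,z)$ from $x$. Its derivative with respect to $(x,z)$ is bounded by $T^{C_1}$.
\end{lemm}

\begin{proof}
For $u=(u',u'')\in T_x\wt M\times T_z\wt M$ with $|u|\leqslant1/4$, let $c(u,\tau)$, $0\leqslant\tau\leqslant1$, be the geodesic from $\exp_xu'$ to $\exp_zu''$. Put $Z=\partial_\tau c$, so that $|Z|\leqslant T+1$. For a sequence $I=(i_1,\dots,i_k)$ of indices of coordinates of $u$, put $Y_I=\nabla_{i_1}\cdots\nabla_{i_{k-1}}\partial_{i_k}c$. We prove by induction on $k$ that $Y_I$ and $\nabla_\tau Y_I$ are bounded by a power of $T$.

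Let $\mathrm{Rm}$ be the curvature tensor. We differentiate the Jacobi equation for $Y_{i_k}$, using $\nabla_iZ=\nabla_\tau Y_i$ and $[\nabla_i,\nabla_\tau]=\mathrm{Rm}(Y_i,Z)$. This gives
\[
\nabla_\tau^2Y_I+\mathrm{Rm}(Y_I,Z)Z=F_I .
\]
Here $F_I=0$ if $k=1$. In general, $F_I$ is a universal polynomial in $Z$, the covariant derivatives of $\mathrm{Rm}$, and the fields $Y_{I'}$, $\nabla_\tau Y_{I'}$ with $I'$ shorter than $I$. As $M$ is compact, the induction hypothesis gives $|F_I|\leqslant T^C$.

Since the curvature is nonpositive, $|Y_I|''\geqslant-|F_I|$ in the sense of distributions. The values of $Y_I$ at $\tau=0$ and $\tau=1$ are bounded independently of $T$. Hence $|Y_I|\leqslant C+\sup|F_I|$. The equation then bounds $\nabla_\tau^2Y_I$, and interpolation on $[0,1]$ bounds $\nabla_\tau Y_I$. This completes the induction.

The derivatives of $\dist^2=|Z|^2$ with respect to $u$ are polynomials in the same quantities, and $|Z|\geqslant1/2$. This proves the first assertion. The second one is the case $k=1$ of the induction.
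\end{proof}

\end{document}
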